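\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,bbm,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{rmk}[lemma]{Remark}
\newtheorem{cor}[lemma]{Corollary}

\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\g{\mathsf{g}}
\def\M{\mathsf{M}}
\numberwithin{equation}{section}

\begin{document}

\title{On the density of states of the Wegner orbital model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Peled, Schenker, Shamis and Sodin showed that the density of states of the Wegner orbital model is bounded uniformly in the number $N$ of orbitals. We strengthen this estimate in three ways. The density of states is analytic in a strip about the real axis, in every dimension, for every coupling and every $N$. The Wegner estimate for deformed block-Gaussian matrices holds with the sharp constant $1/\pi+o(1)$. As $N\to\infty$, the density of states converges uniformly on the real line. The first and third results answer two questions of these authors. The first one includes the Anderson model with Gaussian potential at arbitrary disorder, and all three apply to Gaussian band matrices.
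\end{abstract}

\section{Statement of results}

This paper is concerned with the mean density of eigenvalues in the models introduced by Wegner \cite{W1} to describe a particle with $N$ internal states on a disordered lattice.

Fix $d,r\ge1$. For $x,y\in\Z^d$, let $\|x\|$ be the $\ell^\infty$ norm, and call $x,y$ adjacent ($x\sim y$) if $0<\|x-y\|\le r$. An \emph{orbital operator} acts on functions $\psi:\Z^d\to\mathbb{C}^N$ by
\begin{equation}\label{eq:model}
(H\psi)(x)=V(x)\psi(x)+\sum_{y:\,\|y-x\|\le r}W(x,y)\psi(y)~.
\end{equation}
The $N\times N$ matrices $V(x)$ are independent, with density proportional to $\exp(-\frac{\beta N}{4}\tr V^2)$ on real symmetric matrices (GOE, $\beta=1$) or on Hermitian matrices (GUE, $\beta=2$). The family $W(x,y)=W(y,x)^*$ is independent of $V$, and is real if $\beta=1$. The two basic examples have nearest-neighbour hopping and a coupling constant $g>0$:
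\begin{equation}\label{eq:def}
\begin{array}{lll}
\text{block Anderson:}& W(x,x)=2dg~,& W(x,y)=-g~,\\
\text{Wegner orbital:}& W(x,x)=0~,& W(x,y)=g\,\Xi(x,y)~.
\end{array}
\end{equation}
Here $x,y$ are nearest neighbours, and the entries of the matrices $\Xi(x,y)$ are centred Gaussian of variance $1/N$, real or complex according to $\beta$, and independent up to the Hermitian constraint.

Let $H_\Lambda$ be the restriction of $H$ to a finite set $\Lambda$, and let $\mathcal N(H_\Lambda,I)$ be the number of its eigenvalues in $I$. The density of states $\rho_\Lambda$ is defined by
\[ \E\,\mathcal N(H_\Lambda,I)=N|\Lambda|\int_I\rho_\Lambda(\lambda)\,d\lambda~. \]
It is a smooth function, because the average of the diagonal entries of the $V(x)$, $x\in\Lambda$, contributes an independent Gaussian shift. This argument gives no control as $\Lambda$ or $N$ grows.

Peled, Schenker, Shamis and Sodin \cite[Theorem 2]{PSSS} proved a Wegner estimate which implies that $\rho_\Lambda$ is bounded by an absolute constant. They asked \cite[Section 4, questions 2 and 3]{PSSS} whether the infinite-volume density of states of the models (\ref{eq:def}) converges uniformly as $N\to\infty$, and whether it is smooth, or even analytic, for all $g$ and $N$. We answer both questions affirmatively. Our results concern analyticity (Theorem~\ref{thm:an}), the constant in the Wegner estimate (Theorem~\ref{thm:weg}), and equicontinuity in $N$ (Theorem~\ref{thm:equi}). None of them assumes localisation.

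\paragraph{Analyticity}
The first result holds for operators $H=T+v$ on $\Z^d$ with $N$ orbitals, where $T$ and $v$ are independent and satisfy the following conditions.
\begin{enumerate}
\item[(a)] $(v\psi)(x)=v(x)\psi(x)$, where the real random variables $v(x)$ are independent with a common density $p>0$. The function $p$ extends holomorphically to a strip about $\R$, in which $|p(w)|\le C/(1+|w|^2)$.
\item[(b)] $T$ is Hermitian and $T(x,y)=0$ for $\|x-y\|>r$. The blocks $T(x,y)$ are independent up to the Hermitian constraint, and $\sup_{x,y}\mathbb{P}\{\|T(x,y)\|>h\}\to0$ as $h\to\infty$.
\end{enumerate}
The models (\ref{eq:def}) are of this form, since $v(x)=N^{-1}\tr V(x)$ is Gaussian and independent of $V(x)-v(x)$. For $\Im z>0$ let
\[ \Gamma_\Lambda(x,y;z)=\E\,(H_\Lambda-z)^{-1}(x,y)~. \]
This is an $N\times N$ matrix, which we set to zero unless $x,y\in\Lambda$.

\begin{thm}\label{thm:an}
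Under conditions (a) and (b), there exist $\delta,c,C>0$ such that every $\Gamma_\Lambda(x,y;\cdot)$ extends holomorphically to $\{\Im z>-\delta\}$, and
\begin{equation}\label{eq:an}
\|\Gamma_{\Lambda'}(x,y;z)-\Gamma_\Lambda(x,y;z)\|\le Ce^{-c\dist(x,\Lambda'\setminus\Lambda)}
\end{equation}
for all finite $\Lambda\subset\Lambda'\subset\Z^d$, all $x,y$, and $|\Im z|<\delta$.
\end{thm}

Taking $\Lambda=\Lambda'\setminus\{y\}$, we see that $\|\Gamma_{\Lambda'}(x,y;z)\|\le Ce^{-c\|x-y\|}$. This decay is due to cancellations in the average and does not indicate localisation. The constants in Theorem~\ref{thm:an} depend on the model, and in particular on $N$.

\begin{cor}\label{cor:an}
Suppose in addition that the law of $T$ is translation invariant. Then there is a function $\rho$, bounded and holomorphic in $\{|\Im z|<\delta\}$, such that
\[ \Big|\E\,\mathcal N(H_\Lambda,I)-N|\Lambda|\int_I\rho(\lambda)\,d\lambda\Big|\le C|\partial\Lambda|\,|I| \]
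for every finite $\Lambda$ and every interval $I$. Here $\partial\Lambda$ is the set of sites of $\Lambda$ adjacent to its complement. In particular, $\rho_\Lambda\to\rho$ uniformly on $\R$ along growing cubes.
\end{cor}

\begin{proof}
By (\ref{eq:an}), $\tr\Gamma_\Lambda(x,x;z)$ is bounded in the strip and converges there uniformly as $\Lambda\uparrow\Z^d$. The limit $\gamma(z)$ does not depend on $x$. Set $\rho(z)=(\gamma(z)-\overline{\gamma(\bar z)})/(2\pi iN)$. For real $\lambda$ we have $\pi N|\Lambda|\rho_\Lambda(\lambda)=\sum_{x\in\Lambda}\Im\tr\Gamma_\Lambda(x,x;\lambda)$. It remains to sum (\ref{eq:an}) over $x\in\Lambda$, with $\Lambda'\uparrow\Z^d$.
\end{proof}

Already the case $N=1$ with deterministic $T$ is new to our knowledge: \emph{the Anderson model on $\Z^d$ with Gaussian potential has an analytic density of states at every positive disorder.}

Analyticity at strong disorder or large energy goes back to Edwards and Thouless \cite{ET} and to Constantinescu, Fr\"ohlich and Spencer \cite{CFS}. A gauge-invariant orbital model was treated in a range of parameters by Constantinescu, Felder, Gaw\c{e}dzki and Kupiainen \cite{CFGK}. Smoothness is known in dimension one \cite{ST}, at strong disorder (see \cite{BCKP} and the recent paper \cite{DFS}), and under localisation assumptions \cite{DKM}. For $d\ge2$ and arbitrary disorder, the earlier results we are aware of concern Lloyd's exactly solvable Cauchy potential \cite{Lloyd,KK} and its convolutions with other distributions \cite{Dolai}.

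\paragraph{Wegner estimates}
Following \cite{PSSS}, a \emph{deformed block-Gaussian matrix} is a matrix $H=H_0+\bigoplus_{j=1}^kV(j)$. The $V(j)$ are independent GOE (or GUE) matrices of sizes $N_j$, and $H_0$ is an arbitrary deterministic real symmetric (or Hermitian) matrix. Theorem 2 of \cite{PSSS} states that $\E\,\mathcal N(H,I)\le C\sum_jN_j|I|$ with an unspecified absolute constant. We determine the constant for large blocks. Throughout the paper,
\[ \alpha_N=\big(\log(N+1)\big)^{-1/56}~. \]

\begin{thm}\label{thm:weg}
There is an absolute constant $C$ such that, for every deformed block-Gaussian matrix $H$ and every interval $I$,
\[ \E\,\mathcal N(H,I)\le\sum_{j=1}^k\Big(\frac1\pi+C\alpha_{N_j}\Big)N_j\,|I|~. \]
\end{thm}

The semicircle law for $H_0=0$ shows that $1/\pi$ cannot be lowered. As explained in \cite{APSSS}, this constant was previously available for a single GUE block with $H_0$ of bounded norm, as a consequence of the work of T.~Shcherbina \cite{Shch}.

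\paragraph{Equicontinuity}
In the next theorem nothing is assumed about the size or the joint distribution of the hopping terms.

\begin{thm}\label{thm:equi}
There is a constant $C=C(d,r)$ such that, for every orbital operator (\ref{eq:model}), every finite $\Lambda$ and all $\lambda,\lambda'\in\R$,
\[ |\rho_\Lambda(\lambda)-\rho_\Lambda(\lambda')|\le C\big(|\lambda-\lambda'|^{1/3}+\alpha_N\big)~. \]
\end{thm}

\begin{rmk}
The exponent $1/3$ is optimal. Let $\Lambda$ consist of two sites joined by the identity matrix. As $N\to\infty$, the Stieltjes transform of $\rho_\Lambda$ converges to a solution of $m=\omega/(1-\omega^2)$, $\omega=z+m$. The limiting density therefore has the cusp $|\lambda|^{1/3}$ familiar from \cite{BH}.
\end{rmk}

\medskip\noindent{\em Application \# 1: the models (\ref{eq:def}).}
Let $\rho^{(N)}$ be the infinite-volume density of states. For fixed $g$, the measures $\rho^{(N)}(\lambda)d\lambda$ converge weakly to a probability measure as $N\to\infty$, by the work of Khorunzhiy and Pastur \cite{KhP}. For the Wegner orbital model the limit is the semicircle law of variance $1+2dg^2$.

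\begin{cor}\label{cor:orb}
For either model (\ref{eq:def}), both symmetry classes, and all $d\ge1$ and $g>0$, each $\rho^{(N)}$ is analytic in a strip about $\R$. As $N\to\infty$, the functions $\rho^{(N)}$ converge uniformly on $\R$.
\end{cor}

\begin{proof}
Corollary~\ref{cor:an} gives the analyticity, and shows that $\rho^{(N)}$ inherits the bound of Theorem~\ref{thm:equi}. With $P_\eta(t)=\eta/(\pi(t^2+\eta^2))$, it follows that
\[ \|\rho^{(N)}-P_\eta*\rho^{(N)}\|_\infty\le C(\eta^{1/3}+\alpha_N)~. \]
For fixed $\eta$, weak convergence implies that $P_\eta*\rho^{(N)}$ converges uniformly. Hence $(\rho^{(N)})$ is a Cauchy sequence in the uniform norm.
\end{proof}

\medskip\noindent{\em Application \# 2: Gaussian band matrices.}
Let $\phi\ge0$ be an even, continuous, compactly supported function on $\R^d$ with $\phi(0)>0$ and $\int\phi=1$. The band matrix of bandwidth $b$ is $(\Xi+\Xi^*)/\sqrt2$, where the $\Xi(x,y)$, $x,y\in\Z^d$, are independent centred real (or complex) Gaussian variables of variance $b^{-d}\phi((x-y)/b)$.

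\begin{cor}\label{cor:band}
In every dimension and for every $b\ge1$, the infinite-volume density of states of the band matrix is analytic in a strip about $\R$. As $b\to\infty$, it converges uniformly on $\R$ to $\frac1{2\pi}\sqrt{(4-\lambda^2)_+}$.
\end{cor}

\begin{proof}
For analyticity, apply Corollary~\ref{cor:an} with $N=1$, taking $v$ to be the diagonal. Next, fix $a>0$ such that $\phi\ge\phi(0)/2$ on $[-a,a]^d$, and group the sites into cubes of side $\lceil ab\rceil$. In distribution, the band matrix is then $(\phi(0)a^d/2)^{1/2}$ times an orbital operator with $N=\lceil ab\rceil^d$ and with $r$ bounded uniformly in $b$. Weak convergence to the semicircle law is classical \cite{BMP}, and we conclude as in Corollary~\ref{cor:orb}.
\end{proof}

Pointwise convergence in the bulk, with a much better rate than ours, was obtained by supersymmetric methods for one particular covariance in the unitary case: by Disertori, Pinson and Spencer \cite{DPS} for $d=3$, by Disertori and Lager \cite{DL} for $d=2$, and by M.~and T.~Shcherbina \cite{ShchX2} for $d=1$. Recently, Fan and Zou \cite{FZ} proved convergence to the semicircle density for a one-dimensional real block model, using the local laws for band matrices. Corollaries \ref{cor:orb} and \ref{cor:band} hold in all dimensions and include the spectral edges.

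\section{Proof of the theorems}

The proofs rest on two propositions, one about a single site and one about a single block. They are proved in Sections \ref{s:site} and \ref{s:block}.

Let $q>0$ be a probability density which extends holomorphically to $\{|\Im w|<3\}$, with $|q(w)|\le C/(1+|w|^2)$ there. For $|\Im z|<1$, let $\mu_z$ be the complex measure $q(w-z)\,dw$ on the line $\Im w=1$. It has total mass one, and in the total variation norm
\begin{equation}\label{eq:mu}
\|\mu_z\|\le C~,\qquad\|\mu_z-\mu_{z'}\|\le C|z-z'|~.
\end{equation}
Let $\mathcal H$ be the class of holomorphic functions in the upper half-plane which are bounded on $\{\Im w\ge t\}$ for every $t>0$. We write $m\simeq m'$ if the measures $m,m'$ give the same integral to every function in $\mathcal H$. For $0<\Im z<1$, a shift of the contour shows that $\mu_z$ is equivalent in this sense to the law of $z+t$, where $t$ has density $q$.

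\begin{prop}\label{prop:site}
Let $R_0,M\ge1$ and $0<\eps_0\le1/2$. There is $\eps_*>0$ with the following property. For every $\lambda\in\R$ there exist $\eps\in[\eps_*,\eps_0]$, a probability measure $\nu$ on the line $\Im w=\eps$, and complex measures $\sigma$ on $\{\Im w\ge1,\,|w|>R_0\}$ and $\sigma'$ on $\{|w|=2R_0\}$, such that:
\begin{enumerate}
\item[(i)] $\nu\simeq\mu_\lambda+\sigma$, the total mass of $\sigma$ is zero, and $\|\sigma\|\le1$;
\item[(ii)] $\|\sigma'\|\le\eps^M$, and $\int\varphi\,d\sigma=\int\varphi\,d\sigma'$ for every bounded holomorphic function $\varphi$ on $\{|w|>R_0\}$.
\end{enumerate}
\end{prop}

For the Cauchy density one may take $\sigma=0$, which is Lloyd's observation that averaging over the potential produces absorption. The proposition says that any $q$ produces absorption $\eps$ at the cost of an error $\eps^M$, provided that the test function is holomorphic near infinity. The Green function has this property in the potential at a site, once the contours at the adjacent sites have been shifted as in \cite{CFS}.

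\begin{proof}[Proof of Theorem~\ref{thm:an}]
Multiplying $H$ by a constant, we may assume that $q(w)=p(-w)$ is as above. For $\zeta=(\zeta_u)$, let $G_\Lambda(\zeta)=(T_\Lambda-\zeta)^{-1}$, extended by zero outside $\Lambda$. Here $\zeta$ acts as multiplication by $\zeta_u$ at the site $u$. When all $\Im\zeta_u\ge t>0$, the norm of $G_\Lambda(\zeta)$ is at most $1/t$. Hence, for $0<\Im z<1$,
\[ \Gamma_\Lambda(x,y;z)=\E\int G_\Lambda(\zeta)(x,y)\prod_u\mu_z(d\zeta_u)~, \]
where the remaining expectation is over $T$. The right-hand side is holomorphic for $|\Im z|<1$, which provides the continuation. To prove (\ref{eq:an}) we may take $x=0$ and $0,y\in\Lambda'$. Set
\[ F(\zeta)=G_{\Lambda'}(\zeta)(0,y)-G_\Lambda(\zeta)(0,y)~,\qquad\Delta=(2r+1)^d~. \]

\smallskip\noindent{\em Step 1: good sites.}
Fix $h\ge1$. Call a site $u$ good if $\sum_{u'}\|T(u,u')\|\le h$, and bad otherwise. An edge $u\sim u'$ is good if both its endpoints are good, and bad otherwise. For a finite $X\subset\Z^d$, consider the trees in the adjacency graph which contain $X\cup\{0\}$. Let $\ell(X)$ be the least number of edges, and $\tau(X)$ the least number of good edges, of such a tree.

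If $\tau(X)<\ell(X)/2$, some tree containing $0$ has $n\ge\ell(X)$ edges, at least half of which are bad. This tree contains at least $n/(2\Delta^2)$ pairwise non-adjacent bad sites, and the states of non-adjacent sites are jointly independent. There are at most $\Delta^{2n}$ trees with $n$ edges containing $0$, each with $2^{n+1}$ sets of vertices. By (b), we can therefore fix $h$ so large that $\mathbb{P}\{\tau(X)<\ell(X)/2\}\le4e^{-\ell(X)}$ for all $X$. Then
\begin{equation}\label{eq:perc}
\E\,e^{-\theta\tau(X)}\le5e^{-\theta\ell(X)/2}~,\qquad0<\theta\le1~.
\end{equation}

\smallskip\noindent{\em Step 2: the expansion.}
Apply Proposition~\ref{prop:site} with
\[ R_0=8\Delta h^2~,\qquad M=2\Delta(2d+1)~, \]
and a small $\eps_0$ to be chosen in Step 5. Set $\delta=\eps_*^M$. Fix $z$ with $|\Im z|<\delta$, let $\lambda=\Re z$, and let $\eps,\nu,\sigma,\sigma'$ correspond to this $\lambda$. Until the end of Step 5, the constants $C$ depend only on $d,r,h$ and $q$.

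Condition on $T$. For a good site $u$, put
\[ \pi_u=\nu~,\qquad D_u=\mu_z-\mu_\lambda-\sigma~. \]
For a bad site, let $\pi_u$ be the law of $\lambda+i\delta-v(u)$, and put $D_u=\mu_z-\mu_{\lambda+i\delta}$. In both cases $\pi_u$ is a probability measure, $D_u$ has total mass zero, and $\pi_u\simeq\tilde\pi_u:=\mu_z-D_u$. The measures $D_u$ and $\tilde\pi_u$ are supported in $\{\Im w\ge1\}$ and have norm at most $C$. Since $F$ belongs to $\mathcal H$ in each variable,
\begin{equation}\label{eq:exp}
\int F\prod_{u\in\Lambda'}\mu_z(d\zeta_u)=\sum_{X\subset\Lambda'}F_X~,\qquad
F_X=\int F\prod_{u\in X}D_u(d\zeta_u)\prod_{u\in\Lambda'\setminus X}\pi_u(d\zeta_u)~.
\end{equation}
Any of the $\pi_u$ may be replaced by $\tilde\pi_u$ without changing $F_X$. We estimate $F_X$ in two ways.

\smallskip\noindent{\em Step 3: smallness.} We claim that
\begin{equation}\label{eq:small}
\|F_X\|\le C^{|X|+1}\eps^{M(|X|-2)/\Delta}~.
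\end{equation}
Choose a set $X'\subset X\setminus\{0,y\}$ of at least $(|X|-2)/\Delta$ pairwise non-adjacent sites. Consider all $\zeta$ such that:
\begin{itemize}
\item $\Im\zeta_u\ge1$ at $0$, at $y$, and at the sites adjacent to $X'$;
\item at every other site, either $\Im\zeta_u>0$, or $u$ is a good site of $X'$ and $|\zeta_u|>R_0$.
\end{itemize}
We first show that $F(\zeta)$ is defined for such $\zeta$, and that $\|F(\zeta)\|\le4$.

Suppose that $(T-\zeta)\psi=f$ in $\Lambda$ or in $\Lambda'$, with $f$ supported at $y$. Let $X''\subset X'$ be the set where $\Im\zeta_u\le0$. For $u\in X''$, the equation at $u$ gives $\|\psi(u)\|\le2h|\zeta_u|^{-1}\max_{u'\sim u}\|\psi(u')\|$. Therefore
\[ |\Im\zeta_u|\,\|\psi(u)\|^2\le\frac{4h^2}{R_0}\sum_{u'\sim u}\|\psi(u')\|^2=\frac1{2\Delta}\sum_{u'\sim u}\|\psi(u')\|^2~. \]
Taking the scalar product of the equation with $\psi$ and then the imaginary part, we obtain
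\begin{equation}\label{eq:energy}
\|f\|\,\|\psi(y)\|\ge\sum_u\Im\zeta_u\,\|\psi(u)\|^2\ge\frac12\sum_{u\notin X''}\Im\zeta_u\,\|\psi(u)\|^2~.
\end{equation}
If $f=0$, then $\psi$ vanishes off $X''$, and hence everywhere. Thus $T-\zeta$ is invertible. In general, (\ref{eq:energy}) gives $\max(\|\psi(0)\|,\|\psi(y)\|)\le2\|f\|$, so that $\|F\|\le4$.

Now replace $\pi_u$ by $\tilde\pi_u$ at those sites outside $X$ which are equal to $0$ or $y$ or are adjacent to $X'$. By what we have just shown, $F$ is then bounded and holomorphic in $|\zeta_u|>R_0$ for each good $u\in X'$. So we may replace $\sigma$ by $\sigma'$ at these sites, one after another. After this, the measure at each site of $X'$ has norm at most $C\delta+\eps^M\le C\eps^M$, by (\ref{eq:mu}). At most $\Delta|X|+2$ other sites carry measures of norm at most $C$, and all remaining sites carry probability measures. This proves (\ref{eq:small}).

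\smallskip\noindent{\em Step 4: decay.} With $\theta=\eps^2/(64h^2)$, we claim that
\begin{equation}\label{eq:decay}
\|F_X\|\le C^{|X|+1}\max_{u\in\Lambda'\setminus\Lambda}e^{-2\theta\tau(X\cup\{u\})}~.
\end{equation}
The argument is a variant of the Combes--Thomas estimate \cite{CT}. Let $T^{\mathrm g}$ be the part of $T$ carried by the good edges, and let $P$ be the projection onto the good sites. Then $T^{\mathrm g}=PT^{\mathrm g}P$ and $\|T^{\mathrm g}\|\le h$. Define
\[ \kappa=2h^2/\eps~,\qquad K=T^{\mathrm g}+i\kappa P~,\qquad T(s)=T+(s-1)K~, \]
and let $F_s$ be the function $F$ constructed from $T(s)$.

We have $\|K\|\le\sqrt{\kappa^2+h^2}\le\kappa+\eps/4$ and $e^{2\theta}\le(\kappa+\eps/2)/(\kappa+\eps/4)$. Hence, for complex $s$ with $|s|\le e^{2\theta}$,
\[ \Im T(s)=\Im(sK)-\kappa P\le\tfrac\eps2P~, \]
where $\Im A=(A-A^*)/2i$. Replace $\pi_u$ by $\tilde\pi_u$ at the sites of $\{0,y\}\setminus X$. On the support of the resulting product measure, $\Im\zeta_u\ge\eps$ at every good site, so that $-\Im(T(s)-\zeta)\ge\frac12\Im\zeta$. As in (\ref{eq:energy}), this gives $\|F_s\|\le4$. Let $\Phi(s)$ be the integral of $F_s$ against this product measure. It is holomorphic and bounded by $C^{|X|+1}$ in the disc $|s|<e^{2\theta}$, and $\Phi(1)=F_X$.

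The operator $T(0)-\zeta$ is block diagonal with respect to the connected components of the graph of bad edges, which we call clusters. Expand the two resolvents in powers of $sK$. The coefficient of $s^j$ is a sum over sequences of clusters $\mathcal C_0\ni0,\mathcal C_1,\dots,\mathcal C_j\ni y$, in which consecutive clusters coincide or are joined by a good edge. The term of such a sequence depends only on the variables $\zeta_u$ with $u\in U=\bigcup_i\mathcal C_i$.

If $U$ does not meet $\Lambda'\setminus\Lambda$, the terms for $\Lambda$ and $\Lambda'$ cancel. If $U$ does not contain $X$, the term integrates to zero, because each $D_u$ has mass zero. In the remaining case, $j\ge\tau(X\cup\{u\})$ for some $u\in\Lambda'\setminus\Lambda$. Thus $\Phi$ vanishes at the origin to order at least $\min_u\tau(X\cup\{u\})$, and (\ref{eq:decay}) follows from the Schwarz lemma.

\smallskip\noindent{\em Step 5: summation.}
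Take the geometric mean of (\ref{eq:small}) and (\ref{eq:decay}), bound the maximum by a sum, and apply (\ref{eq:perc}). Since $2\ell(X\cup\{u\})\ge\ell(X)+\|u\|/r$, we get
\[ \E\|F_X\|\le C\eps^{-M/\Delta}\big(C\eps^{2d+1}\big)^{|X|}e^{-\theta\ell(X)/4}\sum_{u\in\Lambda'\setminus\Lambda}e^{-\theta\|u\|/(4r)}~. \]
By walking around a minimal tree, one can list the points of $X$ as $x_1,\dots,x_k$ in such a way that $\sum_i\|x_i-x_{i-1}\|\le2r\ell(X)$, where $x_0=0$. Consequently,
\[ \sum_{|X|=k}e^{-\theta\ell(X)/4}\le\Big(\sum_{x\in\Z^d}e^{-\theta\|x\|/(8r)}\Big)^k\le(C\eps^{-2d})^k~. \]
The sum over $X$ is thus dominated by a geometric series with ratio $C\eps$. Choose $\eps_0$ so that this ratio is at most $1/2$. Since $\eps\ge\eps_*$, the estimate (\ref{eq:an}) follows with constants independent of $\lambda$.
\end{proof}

\medskip
We turn to Theorems \ref{thm:weg} and \ref{thm:equi}. For an $N\times N$ matrix, write $\langle A\rangle=N^{-1}\tr A$. Call a square matrix $A$ \emph{admissible} if $\Im A\le0$ and, in the case $\beta=1$, also $A=A^{\mathsf T}$. By the Schur complement formula, a diagonal block of the inverse of such a matrix, after subtraction of a spectral parameter from the upper half-plane, is again of the same form. In particular, if $H$ is a deformed block-Gaussian matrix and all $\Im\zeta_j>0$, then
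\begin{equation}\label{eq:schur}
(H-\zeta)^{-1}(j,j)=(A+V(j)-i\Im\zeta_j)^{-1}~,
\end{equation}
where $A$ is admissible and depends neither on $V(j)$ nor on $\Im\zeta_j$.

\begin{prop}\label{prop:block}
Let $A$ be an admissible $N\times N$ matrix, let $V$ be sampled from the GOE or GUE, and let $u(\eta)=\E\Im\langle(A+V-i\eta)^{-1}\rangle$. For $0<\eta'\le\eta$,
\[ u(\eta)\le1+C\alpha_N~,\qquad|u(\eta)-u(\eta')|\le C(\eta^{1/3}+\alpha_N)~, \]
with an absolute constant $C$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:weg}]
By (\ref{eq:schur}) and Proposition~\ref{prop:block},
\[ \E\Im\tr(H-\lambda-i\eta)^{-1}\le\sum_jN_j(1+C\alpha_{N_j})~. \]
Integrate over $\lambda\in I$ and let $\eta\to+0$.
\end{proof}

The next lemma deals with many blocks, at a distance from the real axis which is not too small. Its constant does not depend on the number of blocks. The proof adapts the stability arguments of Biane \cite{Biane} and of Ajanki, Erd\H{o}s and Kr\"uger \cite{AEK}.

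\begin{lemma}\label{l:meso}
Let $A$ be an admissible $kN\times kN$ matrix, and let $V=\bigoplus_{x=1}^kV(x)$ have independent GOE or GUE blocks of size $N$. Set $u_x(\eta)=\E\Im\langle(A+V-i\eta)^{-1}(x,x)\rangle$. There are absolute constants $C_0,C$ such that, if $0<\eta_1\le\eta_2\le1$ and $N\ge C_0k\eta_1^{-6}$, then
\[ \frac1k\sum_x|u_x(\eta_2)-u_x(\eta_1)|\le C\eta_2^{1/3}~. \]
\end{lemma}

\begin{proof}
For $\Im z=\eta>0$, let $G=(A+V-z)^{-1}$ and
\[ \g_x=\langle G(x,x)\rangle~,\quad m_x=\E\g_x~,\quad\omega_x=z+m_x~,\quad\M=(A-\omega)^{-1}~. \]
Proposition~\ref{prop:block} gives $0\le\Im m_x\le C$, whence $|\omega_x'|\le C/\eta$ for $\eta\le1$; the prime denotes $d/dz$. Gaussian integration by parts yields
\[ \E G-\M=\M\,\E\Big[\bigoplus_x\big(\g_x-m_x+\mathbbm 1_{\beta=1}N^{-1}G(x,x)^{\mathsf T}\big)\,G\Big]~. \]
We have $\|\M\|,\|G\|\le1/\eta$, and $\operatorname{Var}\g_x\le CN^{-2}\eta^{-4}$ by the Gaussian Poincar\'e inequality. So the holomorphic functions $e_x=m_x-\langle\M(x,x)\rangle$ satisfy $|e_x|\le Ck/(N\eta^4)$ for $\eta\le2$. From now on let $z=i\eta$ with $\eta_1\le\eta\le1$. If $C_0$ is large, then $|e_x|\le\eta^2$ and, by Cauchy's estimate, $|e_x'|\le\eta$.

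Differentiating the definition of $e_x$, we find
\begin{equation}\label{eq:lin}
(1-\mathsf B)\omega'=1+e'~,\qquad\mathsf B_{xy}=\langle\M(x,y)\M(y,x)\rangle=\mathsf B_{yx}~.
\end{equation}
Let $\mathsf F_{xy}=\frac12\langle\M(x,y)\M(x,y)^*+\M(y,x)\M(y,x)^*\rangle$ and $\tilde u_x=\Im\langle\M(x,x)\rangle$. Since $\Im A\le0$, the matrix $\Im\M$ dominates both $\M(\Im\omega)\M^*$ and $\M^*(\Im\omega)\M$. Thus
\[ \sum_y\mathsf F_{xy}\Im\omega_y\le\tilde u_x\le u_x+\eta^2\le\Im\omega_x~, \]
and $\|\mathsf F\|\le1$ by the Schur test. Moreover, $|\mathsf B_{xy}|\le\mathsf F_{xy}$, and
\[ \Re\mathsf B_{xx}=\mathsf F_{xx}-2\langle(\Im\M(x,x))^2\rangle\le\mathsf F_{xx}-2\tilde u_x^2~. \]
Take the real part of the scalar product of (\ref{eq:lin}) with $\omega'$. As $\mathsf B$ is symmetric, we obtain
\[ 2\sum_x\tilde u_x^2|\omega_x'|^2\le\sum_x\Re\omega_x'+Ck~. \]
Here $\tilde u_x$ can be replaced by $u_x$ at the cost of changing $C$. Also $\Re\omega_x'=1+\dot u_x$, where the dot denotes $d/d\eta$. It follows that
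\[ \sum_xu_x^2\dot u_x^2\le\sum_x\dot u_x+Ck~. \]
Let $D$ be the average in the statement of the lemma. Using $(a-b)^4\le(a^2-b^2)^2$ for $a,b\ge0$, and the Cauchy--Schwarz inequality, we get
\[ D^4\le\frac1k\sum_x\big(u_x(\eta_2)^2-u_x(\eta_1)^2\big)^2\le\frac{4\eta_2}k\int_{\eta_1}^{\eta_2}\sum_xu_x^2\dot u_x^2\,d\eta\le4\eta_2(D+C\eta_2)~. \]
Hence $D\le C\eta_2^{1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equi}]
Conditioning on $W$, we may assume that it is deterministic. Since $\rho_\Lambda\le C$, we may also assume that $N$ is large in terms of $d$ and $r$. Set
\[ \eta_0=1/\log N~,\qquad L=\lceil\log^2N\rceil~,\qquad\eta_1=L^{-d-1}~. \]
The main step is to show that
\begin{equation}\label{eq:poisson}
\|\rho_\Lambda-P_\eta*\rho_\Lambda\|_\infty\le C(\eta^{1/3}+\alpha_N)~,\qquad\eta_0\le\eta\le1~.
\end{equation}

Partition $\Z^d$ into cubes of side $L$, and call a site of $\Lambda$ exposed if it is adjacent to another cube. Averaging over the translates of the partition, we can arrange that at most $2dr|\Lambda|/L$ sites are exposed. Let $B$ be the intersection of a cube with $\Lambda$, and let $n_B$ be the number of its exposed sites.

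Write $m_x(\zeta)=\E\langle(H_\Lambda-\zeta)^{-1}(x,x)\rangle$. Fix $\lambda\in\R$ and $0<s\le\eta_1$. For $x\in B$, let $u_x(t)$ be the value of $\Im m_x$ when $\zeta=\lambda+i(s+t)$ on $B$ and $\zeta=\lambda+is$ elsewhere. We make three comparisons.

First,
\begin{equation}\label{eq:c1}
|u_x(0)-u_x(\eta_1)|\le C\alpha_N~.
\end{equation}
To see this, raise $\Im\zeta_x$ from $s$ to $s+\eta_0$, then raise the other $\Im\zeta_y$, $y\in B$, by $\eta_1$, and finally lower $\Im\zeta_x$ to $s+\eta_1$. By (\ref{eq:schur}) and Proposition~\ref{prop:block}, the first and last moves change $\Im m_x$ by at most $C\alpha_N$. For the middle move, cyclicity of the trace gives $\partial m_x/\partial\zeta_y=\partial m_y/\partial\zeta_x$. Since $0\le\Im m_y\le C$, the latter derivative is at most $C/\Im\zeta_x\le C/\eta_0$ in absolute value. So the middle move costs at most $CL^d\eta_1/\eta_0\le C/\log N$.

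Second, condition on the potential outside $B$ and apply Lemma~\ref{l:meso} to the Schur complement on $B$. This is allowed since $N\ge C_0L^d\eta_1^{-6}$, and it gives
\begin{equation}\label{eq:c2}
\sum_{x\in B}|u_x(\eta_1)-u_x(\eta)|\le C|B|\eta^{1/3}~.
\end{equation}

Third, raising $\Im\zeta$ outside $B$ from $s$ to $s+\eta$ changes the Schur complement on $B$ by a matrix of rank at most $Nn_B$. Its inverse has norm at most $1/\eta$ before and after the change. Hence
\begin{equation}\label{eq:c3}
\Big|\sum_{x\in B}\big(u_x(\eta)-\Im m_x(\lambda+i(s+\eta))\big)\Big|\le2n_B/\eta~.
\end{equation}
Sum (\ref{eq:c1})--(\ref{eq:c3}) over the partition, use $1/(L\eta)\le1/\log N$, and let $s\to+0$. This proves (\ref{eq:poisson}).

For $\eta_0\le t\le1$, (\ref{eq:poisson}) shows that the function
\[ P_t*\rho_\Lambda-P_{2t}*\rho_\Lambda=P_t*(\rho_\Lambda-P_t*\rho_\Lambda) \]
has Lipschitz constant at most $C(t^{1/3}+\alpha_N)/t$. For $t>1$, the function $P_t*\rho_\Lambda$ has Lipschitz constant at most $C$. Summing over $t=2^j\eta$, we see that $P_\eta*\rho_\Lambda$ has Lipschitz constant at most $C(\eta^{1/3}+\alpha_N)/\eta$. For $|\lambda-\lambda'|\le1$, the theorem follows by taking $\eta=\max(|\lambda-\lambda'|,\eta_0)$. For $|\lambda-\lambda'|>1$, it follows from $\rho_\Lambda\le C$.
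\end{proof}

\section{Proof of Proposition \ref{prop:site}}\label{s:site}

We begin with a way to move a complex measure to a horizontal line so that it becomes real.

\begin{lemma}\label{l:sweep}
Let $m$ be a complex measure on $\{\Im w\ge1\}$ with real total mass and with $\int\log(2+|w|)\,d|m|<\infty$. Let $S_m(w)=\int(w-w')^{-1}m(dw')$. For $0<\eps\le1/2$ and $\varphi\in\mathcal H$,
\[ \int\varphi\,dm=\frac1\pi\int_\R\varphi(t+i\eps)\Im S_m(t+i\eps)\,dt~. \]
\end{lemma}

\begin{proof}
For a point mass at $i$ this is the Poisson formula, so we may assume that the total mass is zero. Then $S_m(w)=\int k(w,w')\,m(dw')$, where $k(w,w')=(w-w')^{-1}-(w-i)^{-1}$. Integrating along the line $\Im w=\eps$, Cauchy's theorem gives
\[ \frac1{2\pi i}\int\varphi(w)k(w,w')\,dw=\varphi(w')-\varphi(i)~,\qquad\int\varphi(w)\overline{k(w,w')}\,dw=0~. \]
Integrate the first identity against $m$ and the second against $\bar m$. Fubini's theorem applies, because the integral of $|k(\cdot,w')|$ along the line is at most $C\log(2+|w'|)$.
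\end{proof}

Let $S=S_{\mu_\lambda}$. For $\Im w<0$ the contour defining $S(w)$ can be moved to $\R$, whence $\Im S(t)=\pi q(t-\lambda)$ for real $t$. For $0\le\Im w\le1/2$, the bound on $q$ gives $|S'(w)|\le C_1/(1+(\Re w-\lambda)^2)$. Therefore
\begin{equation}\label{eq:ImS}
\Im S(t+i\eps)\ge\pi q(t-\lambda)-\frac{C_1\eps}{1+(t-\lambda)^2}~,\qquad0<\eps\le1/2~.
\end{equation}
We shall compensate for the negative tail by a rational function which is very small near the origin.

Let $R\ge2$, $n\ge1$, and let $a\in\R$ satisfy $|a-\lambda|\le R$. Put
\[ \xi=\frac{iR}{a+iR-w}~,\qquad Q(w)=(1-\xi)^n\sum_{j<n}\binom{n-1+j}j\xi^j~. \]
For $\xi\in[0,1]$, $Q$ is the probability that a coin with probability $\xi$ of heads shows $n$ tails before $n$ heads. Hence, as an identity of polynomials,
\[ 1-Q=\xi^n\sum_{j<n}\binom{n-1+j}j(1-\xi)^j~. \]
The binomial coefficients here add up to at most $4^n$. Outside the disc $\mathcal D=\{|w-a-iR|<R/2\}$ we have $|\xi|\le2$ and $|1-\xi|\le3$, so that
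\begin{equation}\label{eq:Q}
|Q|\le(8|1-\xi|)^n\le24^n~,\qquad|1-Q|\le(12|\xi|)^n~.
\end{equation}
Define
\[ f(w)=\frac{8iC_1\eps\,Q(w)}{(w-a-iR)^2}~,\qquad\sigma=\frac{f(w)\,dw}{2\pi i}\quad\text{on }\partial\mathcal D~, \]
with the circle oriented counterclockwise. The only pole of $f$ is the centre of $\mathcal D$, and $f(w)=O(w^{-2})$ at infinity. Thus $\sigma$ has mass zero, and $S_\sigma=f$ outside $\overline{\mathcal D}$. Also $\|\sigma\|\le8C_1\eps\,24^n$.

Let $w=t+i\eps$. If $|t-a|\ge48R$, then $|1-Q(w)|\le1/4$ by (\ref{eq:Q}), and $(t-a)^2/(w-a-iR)^2$ is within $1/20$ of $1$. Consequently,
\[ \Im f(w)\ge\frac{4C_1\eps}{(t-a)^2}\ge\frac{C_1\eps}{(t-\lambda)^2}~. \]
If $|t-a|\le48R$, then $|f(w)|\le8C_1\eps\,24^n$, whereas $q(t-\lambda)\ge\min_{[-49R,49R]}q>0$. In view of (\ref{eq:ImS}), there is $c_R>0$, depending only on $R$ and $q$, such that
\begin{equation}\label{eq:cond}
\eps\,24^n\le c_R
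\end{equation}
implies both $\|\sigma\|\le1$ and $\Im(S+f)(t+i\eps)\ge0$ for all $t$. Let $\nu$ be the measure with density $\pi^{-1}\Im(S+f)$ on the line $\Im w=\eps$. By Lemma~\ref{l:sweep}, $\nu\simeq\mu_\lambda+\sigma$. In particular, $\nu$ is a probability measure. This gives (i).

Suppose that $\overline{\mathcal D}$ is disjoint from $\{|w|\le2R_0\}$. Let $\sigma'=-f(w)\,dw/(2\pi i)$ on the circle $|w|=2R_0$, oriented counterclockwise. If $\varphi$ is bounded and holomorphic in $\{|w|>R_0\}$, then $\varphi f=O(w^{-2})$, and Cauchy's theorem gives $\int\varphi\,d\sigma=\int\varphi\,d\sigma'$. It remains to choose the parameters so that the discs are disjoint, (\ref{eq:cond}) holds, and
\[ \|\sigma'\|\le2R_0\max_{|w|=2R_0}|f(w)|\le\eps^M~. \]

For large $|\lambda|$, take $a=\lambda$, $R=2$, $n=1$ and $\eps=\min(\eps_0,c_2/24)$. Then $\|\sigma'\|=O(\lambda^{-2})$, so all the requirements hold for $|\lambda|\ge\lambda_0$, with some $\lambda_0$.

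For $|\lambda|\le\lambda_0$, take
\[ a=0~,\qquad R=\max(\lambda_0,\,32R_0\,25^M)~,\qquad\eps=25^{-n}~. \]
On the circle $|w|=2R_0$ we have $|1-\xi|\le4R_0/R$, whence $|Q|\le(32R_0/R)^n\le\eps^M$ by (\ref{eq:Q}). Thus $\|\sigma'\|\le64C_1R_0R^{-2}\eps^{M+1}$. All the requirements, together with $\eps\le\eps_0$, hold for a sufficiently large $n$ independent of $\lambda$.

Only two values of $\eps$ have been used, and we let $\eps_*$ be the smaller one. \qed

\section{Proof of Proposition \ref{prop:block}}\label{s:block}

We use two published results. The first is \cite[Lemma 3.1]{PSSS}: if $A_1,A_2$ are Hermitian, $A_2\le0$ and $\eta>0$, then
\[ \Im\tr(A_1+iA_2-i\eta)^{-1}=\int_\R\Im\tr(A_1+tA_2-i\eta)^{-1}\frac{dt}{\pi(1+t^2)}~. \]
It reduces the proposition to the case of Hermitian $A$, real if $\beta=1$. We assume this from now on, and write $H=A+V$, with eigenvalues $\lambda_i$.

The second is the pair of Wegner and Minami estimates of Aizenman, Peled, Schenker, Shamis and Sodin \cite[Theorems 1 and 2]{APSSS}: for every interval $I$, the count $\mathcal N=\mathcal N(H,I)$ satisfies
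\begin{equation}\label{eq:WM}
\E\,\mathcal N\le CN|I|~,\qquad\E\,\mathcal N(\mathcal N-1)\le(CN|I|)^2~,
\end{equation}
with an absolute constant $C$.

Let $\g(z)=\langle(H-z)^{-1}\rangle$ and $u(\lambda,\eta)=\E\Im\g(\lambda+i\eta)$. By (\ref{eq:WM}), $u\le C$, so we may assume that $N$ is large. Let $\psi\ge0$ be even and non-increasing on $\R_+$. Integrating (\ref{eq:WM}) over its level sets, by the Minkowski and Cauchy--Schwarz inequalities, we obtain
\begin{equation}\label{eq:L2}
\big(\E(\tr\psi(H))^2\big)^{1/2}\le C\Big(N\|\psi\|_1+\sqrt{N\|\psi\|_1\psi(0)}\Big)~.
\end{equation}
In particular,
\begin{equation}\label{eq:L2g}
\big(\E(\Im\g(i\eta))^2\big)^{1/2}\le C\big(1+(N\eta)^{-1/2}\big)~.
\end{equation}
Set $J=\lfloor\frac12\log_2N\rfloor$ and $K=J^{1/4}$, so that $K^{-1/14}$ is comparable to $\alpha_N$. We treat the scales below and above $K/N$ separately. All estimates are uniform in $A$, so those proved at $\lambda=0$ hold at every $\lambda$.

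\begin{lemma}\label{l:micro}
For $0<\eta\le K/N$, we have $|u(0,\eta)-u(0,K/N)|\le CJ^{-1/8}$.
\end{lemma}

\begin{proof}
We translate the eigenvalues near the origin using a logarithmic cut-off, as in the Mermin--Wagner argument. (Arguments of Mermin--Wagner type are used for a different purpose in the study of band matrices in \cite{CPSS,Drogin}.) Let
\[ s_a=2^{-a}~,\qquad\chi(t)=\frac1J\sum_{a=1}^J\frac{s_a^2}{t^2+s_a^2}=\frac1J\sum_{a=1}^Js_a\Im\frac1{t-is_a}~. \]
Regard $\mathsf X=\chi(A+V)$ as a vector field on the space of matrices $V$, with the scalar product $\tr VV'$. Its Gaussian divergence $Y=\frac{\beta N}2\tr V\mathsf X-\operatorname{div}\mathsf X$ satisfies
\[ \E\,\partial_{\mathsf X}\Psi=\E\,\Psi Y~,\qquad\E Y^2\le\frac{\beta N}2\E\tr\mathsf X^2+\E\|\nabla\mathsf X\|_{\mathrm{HS}}^2 \]
for smooth bounded $\Psi$ with bounded gradient; both relations follow by integration by parts. Since $\|\chi\|_2\le C/J$, the first term in the bound is at most $CN^2/J^2$ by (\ref{eq:WM}).

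The eigenvalues of $\nabla\mathsf X$ are the divided differences of $\chi$ at the pairs $(\lambda_i,\lambda_j)$. These are bounded in absolute value by $J^{-1}\sum_as_a\psi_a(\lambda_i)\psi_a(\lambda_j)$, where $\psi_a(t)=(t^2+s_a^2)^{-1/2}$. Therefore
\[ \|\nabla\mathsf X\|_{\mathrm{HS}}^2\le\frac1{J^2}\sum_{a,b}s_as_b\big(\tr\psi_a(H)\psi_b(H)\big)^2~. \]
We have $\|\psi_a\psi_b\|_1\le C(1+|a-b|)/\max(s_a,s_b)$ and $\psi_a(0)\psi_b(0)\le N/\max(s_a,s_b)$. So (\ref{eq:L2}) gives
\[ \E Y^2\le\frac{CN^2}{J^2}\sum_{a,b=1}^J(1+|a-b|)^22^{-|a-b|}\le\frac{CN^2}J~. \]

Take $\Psi=\Im\g(i\eta)=\langle f(H)\rangle$, where $f(t)=\eta/(t^2+\eta^2)$. Then $\partial_{\mathsf X}\Psi=\langle(f'\chi)(H)\rangle$, while $\partial_\lambda u(0,\eta)=-\E\langle f'(H)\rangle$. Since $0\le1-\chi(t)\le|t|/(2s_J)$, $|tf'(t)|\le2f(t)$ and $s_J\ge N^{-1/2}$, we have $|f'|(1-\chi)\le\sqrt Nf$. Together with (\ref{eq:L2g}), this shows that
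\[ |\partial_\lambda u(\lambda,\eta)|\le CNJ^{-1/2}\big(1+(N\eta)^{-1/2}\big)=:\mathcal L_\eta~. \]
Now $u(\cdot,\eta+t)=P_t*u(\cdot,\eta)$ and $0\le u\le C$. Hence, for $0<t\le\eta$,
\[ |u(0,\eta+t)-u(0,\eta)|\le\int P_t(\lambda)\min(\mathcal L_\eta|\lambda|,C)\,d\lambda\le C\sqrt{\mathcal L_\eta\eta}~. \]
The sum of these bounds over the dyadic scales below $K/N$ is at most $CJ^{-1/4}K^{1/2}=CJ^{-1/8}$.
\end{proof}

Above the scale $K/N$ we use the self-consistent equation, in the manner of \cite{ESY}. Let $m_A(\omega)=\langle(A-\omega)^{-1}\rangle$.

\begin{lemma}\label{l:sc}
Let $\kappa,\eta\in(0,1]$ satisfy $\kappa N\eta\ge20$, and let $\g=\g(i\eta)$. The event
\[ \mathcal E_\eta=\big\{\Im\g>\kappa~,\ |\g-m_A(i\eta+\g)|>\kappa^3/10\big\} \]
has probability at most $C\kappa^{-5}(N\eta)^{-1/2}$.
\end{lemma}

\begin{proof}
By invariance we may take $A$ diagonal, with entries $a_j$. Let $G=(H-i\eta)^{-1}$ and $\omega=i\eta+\g$. Let $G^{(j)}$ be the resolvent of $H$ with row and column $j$ removed, and let $\mathbf h$ be the $j$-th column of $V$ without its diagonal entry. The quantity $\g^{(j)}=N^{-1}\tr G^{(j)}$ satisfies $|\g-\g^{(j)}|\le1/(N\eta)$. The Schur complement formula reads
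\[ G_{jj}^{-1}=a_j-\omega+Z_j~,\qquad Z_j=V_{jj}-\mathbf h^*G^{(j)}\mathbf h+\g~. \]
Given $G^{(j)}$, the quadratic form has mean $\g^{(j)}$ and variance at most $2\Im\g^{(j)}/(N\eta)$. Thus $\E|Z_j|^2\le C/(N\eta)$.

If $\Im\g>\kappa$, then $S:=\Im\g^{(j)}\ge\kappa/2$. Condition on $G^{(j)}$ with this property. Then
\[ |G_{jj}|^{-1}\ge\mathbf h^*(\Im G^{(j)})\mathbf h=\sum_lb_l\xi_l^2~, \]
where the $\xi_l$ are independent standard real Gaussian variables, $\sum_lb_l=S$, and $0\le b_l\le1/(N\eta)\le S/10$. By concavity of the logarithm, the Laplace transform of this sum is
\[ \prod_l(1+2tb_l)^{-1/2}\le(1+tS/5)^{-5}~. \]
So the conditional expectation of $|G_{jj}|^2$ is at most $\int_0^\infty t(1+tS/5)^{-5}dt\le C\kappa^{-2}$. Finally,
\[ \g-m_A(\omega)=-\frac1N\sum_j\frac{Z_jG_{jj}}{a_j-\omega}~. \]
The Cauchy--Schwarz inequality gives $\E\,|\g-m_A(\omega)|\,\mathbbm 1_{\Im\g>\kappa}\le C\kappa^{-2}(N\eta)^{-1/2}$, and the lemma follows from Markov's inequality.
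\end{proof}

We can now prove the proposition. Let $K/N\le\eta\le1/10$; larger $\eta$ are covered, in the second assertion, by the bound $u\le C$. Put
\[ \kappa=\max\big((10\eta)^{1/3},K^{-1/14}\big)~. \]
Consider the chain of scales consisting of $\eta$ and of the numbers $2^jK/N\le\eta$, $j\ge0$. By Lemma~\ref{l:sc}, outside an event $\mathcal E$ of probability at most $C\kappa^{-5}K^{-1/2}$, none of the events $\mathcal E_t$ occurs for $t$ in the chain. We work on the complement of $\mathcal E$.

Let $t_1,t_2$ be two scales of the chain at which $\g_j=\g(it_j)$ satisfies $\Im\g_j>\kappa$. Write $\omega_j=it_j+\g_j$ and $R_j=(A-\omega_j)^{-1}$. Then $\Im\langle R_j\rangle\ge0.9\kappa$, and
\begin{equation}\label{eq:R}
\langle R_jR_j^*\rangle=\frac{\Im m_A(\omega_j)}{\Im\omega_j}\le1+\frac{\kappa^2}{10}~.
\end{equation}
It follows that
\[ 1-\Re\langle R_1R_2\rangle=1-\tfrac12\langle R_1R_1^*+R_2R_2^*\rangle+\tfrac12\langle|R_1-R_2^*|^2\rangle\ge-\tfrac{\kappa^2}{10}+\tfrac12(1.8\kappa)^2\ge\kappa^2~. \]
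On the other hand,
\[ (\omega_1-\omega_2)(1-\langle R_1R_2\rangle)=i(t_1-t_2)+(\g_1-m_A(\omega_1))-(\g_2-m_A(\omega_2)) \]
has absolute value at most $3\kappa^3/10$. We conclude that $|\g_1-\g_2|<\kappa$.

The values of $\Im\g$ at consecutive scales of the chain differ by a factor of at most $2$. Suppose that one of the values exceeds $4\kappa$. Moving along the chain from it, we find inductively that each value exceeds $\kappa$, is therefore within $\kappa$ of the initial one, and so exceeds $3\kappa$. Otherwise, all the values lie in $[0,4\kappa]$. In both cases
\[ |\Im\g(i\eta)-\Im\g(iK/N)|\le4\kappa~. \]
By (\ref{eq:L2g}), the event $\mathcal E$ contributes at most $C\kappa^{-5/2}K^{-1/4}\le CK^{-1/14}$ to either expectation. Thus
\[ |u(0,\eta)-u(0,K/N)|\le C(\eta^{1/3}+\alpha_N)~. \]
Together with Lemma~\ref{l:micro}, this proves the second assertion.

For the first assertion take $\eta=K/N$, so that $\kappa=K^{-1/14}$. Outside $\mathcal E$, either $\Im\g\le\kappa$, or (\ref{eq:R}) gives
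\[ \Im\g\le|m_A(i\eta+\g)|+\kappa^3/10\le1+\kappa~. \]
Hence $u(\lambda,K/N)\le1+C\alpha_N$ for all $\lambda$. The bound extends to smaller $\eta$ by Lemma~\ref{l:micro}, and to larger $\eta$ by convolution with the Poisson kernel. \qed

\section{Concluding remarks}

\paragraph{Lower bounds on the density of states}
It is suggested in \cite[Section 4]{PSSS} that the Wegner estimate has a matching lower bound on each interval near the origin. For the Wegner orbital model and for band matrices with large $N$ or $b$, Corollaries \ref{cor:orb} and \ref{cor:band} confirm this in infinite volume, on every compact subset of the bulk.

\paragraph{The role of the lattice}
Theorem~\ref{thm:weg} holds for an arbitrary deformation, whereas the other two theorems use the geometry of $\Z^d$. In Theorem~\ref{thm:an}, the error $\eps^M$ has to beat the volume of a ball of radius $\eps^{-2}$. In Theorem~\ref{thm:equi}, large cubes need to have a small boundary. Neither proof applies to a regular tree.

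\paragraph{Open questions}
\begin{enumerate}
\item The first question of \cite{PSSS} asks whether exponential localisation fails for $d\ge3$ and $g\ge C(d)N^{-1/2}$. We do not address it. Our method averages holomorphic functions of the potential, so it gives no information on the absolute value of the Green function. For related progress, see \cite{TYY} on orbital models in finite volume, and the preprint \cite{OAI} on the Anderson model with uniformly distributed potential.
\item The error $\alpha_N$ is surely not optimal. It originates in Proposition~\ref{prop:block}. Can it be replaced by a power of $N$?
\item What is the true width of the strip of analyticity, as a function of $N$ and $g$? The proof of Theorem~\ref{thm:an} gives only a very small width.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{APSSS} M.~Aizenman, R.~Peled, J.~Schenker, M.~Shamis, S.~Sodin, Matrix regularizing effects of Gaussian perturbations, Commun.\ Contemp.\ Math.\ 19 (2017), 1750028; arXiv:1509.01799.

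\bibitem{AEK} O.~Ajanki, L.~Erd\H{o}s, T.~Kr\"uger, Singularities of solutions to quadratic vector equations on the complex upper half-plane, Comm.\ Pure Appl.\ Math.\ 70 (2017), 1672--1705.

\bibitem{Biane} P.~Biane, On the free convolution with a semi-circular distribution, Indiana Univ.\ Math.\ J.\ 46 (1997), 705--718.

\bibitem{BMP} L.~V.~Bogachev, S.~A.~Molchanov, L.~A.~Pastur, On the density of states of random band matrices, Math.\ Notes 50 (1991), 1232--1242.

\bibitem{BCKP} A.~Bovier, M.~Campanino, A.~Klein, J.~F.~Perez, Smoothness of the density of states in the Anderson model at high disorder, Comm.\ Math.\ Phys.\ 114 (1988), 439--461.

\bibitem{BH} E.~Br\'ezin, S.~Hikami, Universal singularity at the closure of a gap in a random matrix theory, Phys.\ Rev.\ E 57 (1998), 4140--4149.

\bibitem{CPSS} G.~Cipolloni, R.~Peled, J.~Schenker, J.~Shapiro, Dynamical localization for random band matrices up to $W\ll N^{1/4}$, Comm.\ Math.\ Phys.\ 405 (2024).

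\bibitem{CT} J.-M.~Combes, L.~Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, Comm.\ Math.\ Phys.\ 34 (1973), 251--270.

\bibitem{CFGK} F.~Constantinescu, G.~Felder, K.~Gaw\c{e}dzki, A.~Kupiainen, Analyticity of density of states in a gauge-invariant model for disordered electronic systems, J.\ Stat.\ Phys.\ 48 (1987), 365--391.

\bibitem{CFS} F.~Constantinescu, J.~Fr\"ohlich, T.~Spencer, Analyticity of the density of states and replica method for random Schr\"odinger operators on a lattice, J.\ Stat.\ Phys.\ 34 (1984), 571--596.

\bibitem{DFS} M.~Disertori, L.~Fresta, L.~Schonlau, Density of states for random Schr\"odinger operators with linearly correlated heavy-tailed disorder, arXiv:2611.30529.

\bibitem{DL} M.~Disertori, M.~Lager, Density of states for random band matrices in two dimensions, arXiv:1606.09387.

\bibitem{DPS} M.~Disertori, H.~Pinson, T.~Spencer, Density of states for random band matrices, Comm.\ Math.\ Phys.\ 232 (2002), 83--124.

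\bibitem{Dolai} D.~R.~Dolai, Smoothness of integrated density of states and level statistics of the Anderson model when single site distribution is convolution with the Cauchy distribution, arXiv:2203.04569.

\bibitem{DKM} D.~R.~Dolai, M.~Krishna, A.~Mallick, Regularity of the density of states of random Schr\"odinger operators, arXiv:1904.11854.

\bibitem{Drogin} R.~Drogin, Localization of one-dimensional random band matrices, arXiv:2508.05802.

\bibitem{ET} J.~T.~Edwards, D.~J.~Thouless, Regularity of the density of states in Anderson's localized electron model, J.\ Phys.\ C 4 (1971), 453--457.

\bibitem{ESY} L.~Erd\H{o}s, B.~Schlein, H.-T.~Yau, Wegner estimate and level repulsion for Wigner random matrices, Int.\ Math.\ Res.\ Not.\ (2010), 436--479.

\bibitem{FZ} J.~Fan, G.~Zou, Poisson statistics of one-dimensional random band matrices, arXiv:2609.23389.

\bibitem{KhP} A.~M.~Khorunzhy [Khorunzhiy], L.~A.~Pastur, Limits of infinite interaction radius, dimensionality and the number of components for random operators with off-diagonal randomness, Comm.\ Math.\ Phys.\ 153 (1993), 605--646.

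\bibitem{KK} W.~Kirsch, M.~Krishna, Analyticity of density of states for the Cauchy distribution, arXiv:2006.15840.

\bibitem{Lloyd} P.~Lloyd, Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states, J.\ Phys.\ C 2 (1969), 1717--1725.

\bibitem{OAI} OpenAI, Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three, preprint (2026), github.com/openai/math.

\bibitem{PSSS} R.~Peled, J.~Schenker, M.~Shamis, S.~Sodin, On the Wegner orbital model, Int.\ Math.\ Res.\ Not.\ (2019), 1030--1058; arXiv:1608.02922.

\bibitem{ShchX2} M.~Shcherbina, T.~Shcherbina, Transfer matrix approach to 1d random band matrices: density of states, J.\ Stat.\ Phys.\ (2016); arXiv:1603.08476.

\bibitem{Shch} T.~Shcherbina, On universality of bulk local regime of the deformed Gaussian unitary ensemble, J.\ Math.\ Phys.\ Anal.\ Geom.\ 5 (2009), 396--433.

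\bibitem{ST} B.~Simon, M.~Taylor, Harmonic analysis on $SL(2,\R)$ and smoothness of the density of states in the one-dimensional Anderson model, Comm.\ Math.\ Phys.\ 101 (1985), 1--19.

\bibitem{TYY} S.~K.~Truong, F.~Yang, J.~Yin, On the localization length of finite-volume random block Schr\"odinger operators, arXiv:2503.11382.

\bibitem{W1} F.~Wegner, Disordered system with $n$ orbitals per site: $n=\infty$ limit, Phys.\ Rev.\ B 19 (1979), 783--792.

\end{thebibliography}
\end{document}
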